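\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\mathrm{Re}\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Eigenfunction mass near a rough boundary]{Non-concentration estimates up to a rough boundary and the Neumann threshold $C^{1,2/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi_\lambda$ be an $L^2$-normalized eigenfunction of frequency $\lambda$ on a domain $\Omega$ in a compact Riemannian $n$-manifold. For $C^\infty$ boundary and $n\geq3$, Christianson and Toth showed that
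\[
\|\phi_\lambda\|^2_{L^2(B(x_0,\mu)\cap\Omega)}=O(\mu),\qquad x_0\in\overline\Omega,\quad \mu\geq C\lambda^{-1}.
\]
In Theorem \ref{thm1} we prove this bound, also for spectral clusters, with Dirichlet conditions on every Lipschitz domain, $n\geq2$. With Neumann conditions we prove it on $C^{1,2/3}$ domains when $n=2$, and on $C^{1,1/\sqrt2}$ domains when $n\geq3$.

In Theorem \ref{thm2} we construct, for each $n\geq2$, a Euclidean domain that is $C^{1,\alpha}$ for all $\alpha<2/3$ and has Neumann eigenfunctions whose mass collapses to one point. Thus $2/3$ is the exact H\"older threshold on surfaces. The sup bound $O(\lambda^{\frac{n-1}2})$ holds in all cases of Theorem \ref{thm1}, whereas Neumann eigenfunctions of a $C^1$ domain can be as large as $\lambda^{\frac n2-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

How much of the mass of a high-frequency eigenfunction can lie in a small ball? On a closed manifold, Sogge \cite{So2} observed that a solution of $-\Delta\phi_\lambda=\lambda^2\phi_\lambda$ obeys
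\begin{equation}\label{nc}
\|\phi_\lambda\|^2_{L^2(B(x_0,\mu))}\leq C\mu\,\|\phi_\lambda\|^2_{L^2},\qquad \mu\geq C\lambda^{-1}.
\end{equation}
Christianson and Toth \cite[Theorem 1]{CT1} extended \eqref{nc} up to a $C^\infty$ boundary, for Dirichlet and Neumann conditions and $n\geq3$. They expected it to remain true for $n=2$ and for $C^2$ boundaries. In \cite{CT2} they treat piecewise smooth convex planar domains on scales $\mu\geq\lambda^{-1+\ep}$.

At the wavelength scale, \eqref{nc} amounts to the sup bound $O(\lambda^{(n-1)/2})$. For smooth boundaries that bound is due to Grieser \cite{Gr} and, for spectral clusters, to Sogge \cite{So1}. For polygons see \cite{BFM}. Smith \cite{Sm} proved it for operators with Lipschitz coefficients, which covers boundaries regular enough for reflection to produce a Lipschitz metric. Flattening a $C^{1,\alpha}$ boundary gives only $C^\alpha$ coefficients, and for general coefficients of that class eigenfunctions can concentrate at a point \cite{CZ,KST}. We show that \eqref{nc} nevertheless survives well below $C^{1,1}$, and that the two boundary conditions behave very differently there.

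Throughout, $\Omega$ is a domain in a closed $C^\infty$ Riemannian manifold $(\tilde\Omega,g)$ of dimension $n\geq2$. This includes bounded Euclidean domains and compact manifolds with smooth boundary. We call $\Omega$ Lipschitz, or $C^{1,\alpha}$, if in smooth local coordinates it is the region above a graph of that class. A \emph{cluster of frequency} $\lambda\geq1$ is a linear combination of eigenfunctions with frequencies in $[\lambda-1,\lambda]$.

\begin{theorem}\label{thm1}
Assume one of the following:
\begin{itemize}
\item[(a)] the boundary condition is Dirichlet and $\Omega$ is Lipschitz;
\item[(b)] the boundary condition is Neumann, $n=2$, and $\Omega$ is $C^{1,2/3}$;
\item[(c)] the boundary condition is Neumann, $n\geq3$, and $\Omega$ is $C^{1,1/\sqrt2}$.
\end{itemize}
Then there is $C=C(\Omega,g)$ such that every cluster $u$, of any frequency, satisfies
\begin{equation}\label{main}
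\|u\|^2_{L^2(B(x_0,\mu)\cap\Omega)}\leq C\mu\,\|u\|^2_{L^2(\Omega)}\qquad\text{for all }x_0\in\overline\Omega,\ \mu>0.
\end{equation}
\end{theorem}

The exponent in (b) cannot be lowered, even for exact eigenfunctions of a fixed Euclidean domain.

\begin{theorem}\label{thm2}
Let $n\geq2$. For each of the following statements there are a bounded domain $\Omega\subset\R^n$, a point $x_0\in\p\Omega$, and $L^2$-normalized Neumann eigenfunctions $\phi_i$ with frequencies $\lambda_i\to\infty$ for which it holds.
\begin{itemize}
\item[(a)] The boundary is $C^{1,\alpha}$ for every $\alpha<2/3$ and $C^\infty$ away from $x_0$, and $|\phi_i|^2dx$ converges weakly to the Dirac mass at $x_0$.
\item[(b)] The boundary is $C^1$, and $\|\phi_i\|_{L^2(B(x_0,\mu_i)\cap\Omega)}\to1$ for some radii $\mu_i\leq\lambda_i^{-1+o(1)}$.
\end{itemize}
\end{theorem}

\begin{remark}
The power of $\mu$ in \eqref{main} is optimal on all scales $\lambda^{-1}\leq\mu\leq1$, as the radial eigenfunctions of a ball show.
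\end{remark}

\begin{remark}
For Neumann conditions and $n\geq3$ we do not decide the range $2/3\leq\alpha<1/\sqrt2\approx0.707$. There our proof gives \eqref{main} with an extra factor $\lambda^{(1-2\alpha^2)/(1+2\alpha)}\leq\lambda^{1/21}$. The only missing step is Proposition \ref{surface}, whose proof is two-dimensional.
\end{remark}

\begin{remark}
The number $2/3$ comes from whispering gallery modes, which occupy a layer of width $\lambda^{-2/3}$. A ripple in the wall, with period half a wavelength and slope slightly larger than $\lambda^{-2/3}$, can turn such a Neumann mode around by Bragg reflection and so trap it. This is a boundary counterpart of the oscillating coefficients of \cite{CZ,KST}. For other mechanisms of Neumann localization, at spikes and slits, see \cite{JS}.
\end{remark}

The proofs are stationary, as in \cite{CT1,CT2}. We use Rellich's identity (compare \cite{HT,BHT}) and Morawetz multipliers, in the manner of Perthame and Vega \cite{PeV}. The endpoint in (b) rests on a quartic identity, modelled on the bilinear virial identities of Planchon and Vega \cite{PlV} and on Serre's estimates for determinants of divergence-free tensors \cite{Se}. In Theorem \ref{thm2} we pass from quasimodes to eigenfunctions by a spectral flow argument, an idea taken from Hassell \cite{Ha}.

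\section{Proof of Theorem \ref{thm1}}

\subsection{Notation and basic identities}
Put $h=\lambda^{-1}$. Eigenfunctions are bounded, so we may assume that $h$ is small. It suffices to consider the set $\cU_h$ of real clusters of frequency $\lambda$ and $L^2$ norm at most $1$. Note that $-h^2\Delta$ maps $\cU_h$ into itself. For $u\in\cU_h$ write
\[
p=h\nabla u,\qquad e=u^2+|p|^2,\qquad \cL=u^2-|p|^2,\qquad F=(h^2\Delta+1)u .
\]
Then $\int e\leq2$ and $\|F\|_{L^2}\leq2h$. Volume integrals are over $\Omega$, or over the part of the indicated set that lies in $\Omega$. The outer unit normal is $\nu$. Implicit constants are independent of $h$ and $u$. In the Neumann case we assume that $\Omega$ is $C^{1,\alpha}$ with $1/2<\alpha<1$.

For $z\in\overline\Omega$ let
\[
A_z^2=h^{-n}\sum_{i=0}^{n+1}\int_{B(z,2h)}|(h^2\Delta)^iu|^2 .
\]
We use the standard local elliptic estimates
\begin{equation}\label{elliptic}
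\sup|u|\lesssim A_z,\qquad\text{and in the Neumann case}\qquad \sup|p|+h^\alpha[p]_{C^\alpha}\lesssim A_z,
\end{equation}
with the left sides taken over $B(z,h)\cap\Omega$. They follow by rescaling to unit size, iterating the local $L^q$ estimates, and applying the $C^{1,\alpha}$ estimate for the conormal problem \cite{GT,Li}. In the Neumann case, interior estimates then give $|\nabla^2u|\leq C_h\,\mathrm{dist}(\cdot,\p\Omega)^{\alpha-1}$. Thus $u\in C^{1,\alpha}(\overline\Omega)\cap H^2(\Omega)$, which justifies the integrations by parts below.

Testing the equation against $qu$, with $q$ Lipschitz, gives
\begin{equation}\label{lag}
\int q\cL=\int\big(hu\,\nabla q\cdot p+quF\big).
\end{equation}
For a Lipschitz vector field $X$ set
\[
R(X)=\int\big(2\nabla X(p,p)+\cL\dv X+2F\,Xu\big),\qquad \nabla X(p,p)=g(\nabla_pX,p).
\]
If $|X|+h|q|\lesssim1$, then by \eqref{lag}
\begin{equation}\label{rellich}
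R(X)=\int\big(2\nabla X(p,p)+(\dv X-q)\cL+hu\,\nabla q\cdot p\big)+O(1).
\end{equation}
The integrand defining $R(X)$ is the divergence of $2(X\cdot p)p+\cL X$. Hence
\begin{equation}\label{neu}
R(X)=\int_{\p\Omega}(X\cdot\nu)\,\cL\qquad\text{in the Neumann case.}
\end{equation}

\subsection{Reduction to a boundary term}
In coordinates $x$ in which the metric is Euclidean at the point $z$, put
\[
\langle x-z\rangle=(|x-z|^2+\mu^2)^{1/2},\qquad X_z=\frac{x-z}{\langle x-z\rangle}.
\]
Let $r=|x-z|$, and let $p_\perp$ be the part of $p$ orthogonal to $x-z$. Since $g_{ij}-\delta_{ij}=O(r)$,
\begin{equation}\label{hess}
\nabla X_z(p,p)=\frac{r^2|p_\perp|^2+\mu^2|p|^2}{\langle x-z\rangle^3}+O(|p|^2).
\end{equation}

Fix small numbers $r_1\ll r_0$. To each $z\in\overline\Omega$ and $\mu\in[h,r_1]$ we attach a \emph{Morawetz field} $X$ as follows. In both cases $\kappa\geq0$ is a cutoff in the chart, with uniformly bounded derivatives, equal to $1$ for $r\leq2r_1$.
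\begin{itemize}
\item In the Dirichlet case, use normal coordinates at $z$ and put $X=\kappa X_z$. Do the same in the Neumann case if $\mathrm{dist}(z,\p\Omega)\geq r_0$, taking $\kappa$ supported in $\Omega$.
\item In the remaining Neumann case, use Fermi coordinates along the normal geodesic through $z$ and a nearest boundary point. The metric is Euclidean on the $x_n$-axis and $z=(0,s)$. Locally $\Omega=\{x_n>f(x')\}$, with $f(0)=0$, $\nabla f(0)=0$ and $\|f\|_{C^{1,\alpha}}\lesssim1$. Put $z^*=(0,-s)$ and $X=\kappa(X_z+X_{z^*})$.
\end{itemize}

\begin{lemma}\label{morawetz}
Let $\Lambda\geq1$, and suppose that $|R(X)|\leq\Lambda$ for all Morawetz fields and all $u\in\cU_h$. Then for $u\in\cU_h$, $z\in\overline\Omega$ and $\mu\geq h$,
\begin{equation}\label{mor}
\int_{B(z,\mu)}e\lesssim\Lambda\mu,\qquad A_z^2\lesssim\Lambda h^{1-n},\qquad \int_{h<r<r_1}\frac{|p_\perp|^2}{r}\lesssim\Lambda .
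\end{equation}
Moreover $\int_{B(z,\mu)}u^2\lesssim\Lambda\mu$ for all $\mu>0$.
\end{lemma}

\begin{proof}
Let $Q<\infty$ be the supremum of $\mu^{-1}\int_{B(z,\mu)}e$ over $u\in\cU_h$, $z\in\overline\Omega$ and $\mu\geq C_0h$, where $C_0\geq1$ will be chosen. For centres outside $\overline\Omega$ the same ratio is at most $2Q$.

Let $C_0h\leq\mu\leq r_1$ and take $q=\dv X$ in \eqref{rellich}. Then $|q|\lesssim\mu^{-1}$ and $|\nabla q|\lesssim\langle x-z\rangle^{-2}+\langle x-z^*\rangle^{-2}$, where the last term occurs only in the second case. Summing over dyadic annuli gives $\int e|\nabla q|\lesssim Q/\mu$. By \eqref{hess}, the field $X_{z^*}$ contributes at least $-C|p|^2$ to $\nabla X(p,p)$. Therefore
\[
\int\kappa\,\frac{r^2|p_\perp|^2+\mu^2|p|^2}{\langle x-z\rangle^3}\lesssim\Lambda+\frac{hQ}\mu .
\]
By \eqref{lag} with $q=\kappa\mu^2\langle x-z\rangle^{-3}$, we may replace $|p|^2$ by $e$ on the left. Radii $\mu\geq r_1$ are trivial, so $Q\lesssim\Lambda+Q/C_0$. Fixing $C_0$ large gives $Q\lesssim\Lambda$.

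This proves the first bound in \eqref{mor}. The second follows because $(-h^2\Delta)^iu\in\cU_h$, and the third by taking $\mu=C_0h$ above. For $\mu<h$, \eqref{elliptic} gives $\int_{B(z,\mu)}u^2\lesssim\Lambda\mu^nh^{1-n}\leq\Lambda\mu$.
\end{proof}

\subsection{Dirichlet conditions on a Lipschitz boundary}
We claim that $R(Y)\geq0$ for every smooth field $Y$ with $Y\cdot\nu\geq0$ almost everywhere. Indeed, the distribution $Y1_\Omega=-(Y\cdot\nu)\,d\sigma$ is nonpositive, so $1_\Omega\circ e^{tY}\leq1_\Omega$ almost everywhere for $t\geq0$. Extending $u$ by zero, we get $u_t=u\circ e^{tY}\in H^1_0(\Omega)$. Now $u$ minimizes
\[
J(v)=\int\big(|h\nabla v|^2-2(u-F)v\big)
\]
over $H^1_0(\Omega)$. A change of variables shows that the right derivative of $J(u_t)$ at $t=0$ is
\[
\int\big(2\nabla Y(p,p)-|p|^2\dv Y-2(u-F)Yu\big)=R(Y),
\]
and the claim follows.

A partition of unity gives a fixed smooth field $Z$ with $Z\cdot\nu\geq1$ almost everywhere. Applying the claim to $Y=\|X\|_\infty Z\pm X$, we obtain
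\[
|R(X)|\leq\|X\|_\infty R(Z)\lesssim\|X\|_\infty .
\]
So Lemma \ref{morawetz} applies with $\Lambda=O(1)$. This proves Theorem \ref{thm1}(a).

\subsection{Neumann conditions: estimates in the boundary layer}
The boundary density $\cL$ in \eqref{neu} has no sign, so we estimate it as a functional on $C^\alpha$. Let $\rho=\mathrm{dist}(\cdot,\p\Omega)$ and define
\[
M=\sup_{u\in\cU_h}\ \sup_{\delta\geq h}\ \frac1\delta\int_{\rho<\delta}e,\qquad K=1+h^\alpha M .
\]
Cover $\p\Omega$ by balls $B(z,h)$, $z\in\p\Omega$, whose doubles have bounded overlap. Summing over their centres and using \eqref{elliptic},
\begin{equation}\label{trace}
\int_{\p\Omega}e\lesssim h^{n-1}\sum_zA_z^2\lesssim M .
\end{equation}

\begin{proposition}\label{layer}
For Neumann conditions, $n\geq2$ and $1/2<\alpha<1$:
\begin{itemize}
\item[(i)] $M\lesssim h^{-(1+\alpha)/(1+2\alpha)}$;
\item[(ii)] $\big|\int_{\p\Omega}\chi\cL\big|\lesssim K\|\chi\|_{C^\alpha(\p\Omega)}$ for all $\chi\in C^\alpha(\p\Omega)$ and $u\in\cU_h$;
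\item[(iii)] the hypothesis of Lemma \ref{morawetz} holds with $\Lambda=CK$.
\end{itemize}
\end{proposition}

By (i), $K\lesssim1+h^{(2\alpha^2-1)/(1+2\alpha)}$. Taking $\alpha=1/\sqrt2$ in (iii) therefore proves Theorem \ref{thm1}(c).

\begin{proof}
Extend $-\nu$ to a $C^\alpha$ field $N$ that has unit length near $\p\Omega$. Mollify at a scale $\ell\leq\ell_0$ and normalize near $\p\Omega$. This gives smooth fields $N_\ell$, of unit length on a fixed collar, with
\[
\|N_\ell\|_{C^\alpha}\lesssim1,\qquad|N_\ell-N|\lesssim\ell^\alpha,\qquad|\nabla N_\ell|\lesssim\ell^{\alpha-1}.
\]
Where it exists, $\nabla\rho$ is the unit tangent of a geodesic of length $\rho$ that leaves $\p\Omega$ normally. Thus $|\nabla\rho-N|\lesssim\rho^\alpha$ almost everywhere. For $h\leq\delta\leq\ell$ it follows that
\begin{equation}\label{angle}
|N_\ell-\nabla\rho|^2+|1-N_\ell\cdot\nabla\rho|\lesssim(\ell+\rho)^{2\alpha}\leq\ell^{2\alpha}(1+\rho/\delta)^2 .
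\end{equation}
Put $w_\delta=\exp(-\rho/\delta)$, $p_\rho=p\cdot\nabla\rho$ and $E(\delta)=\delta^{-1}\int w_\delta\,p_\rho^2$. By the definition of $M$,
\[
\frac1\delta\int w_\delta\,(1+\rho/\delta)^2e\lesssim M_\delta:=\min(M,\delta^{-1}).
\]

\smallskip
\emph{The normal energy.} Use \eqref{rellich} with $X=(1-w_\delta)N_\ell$ and $q=w_\delta/\delta$. Then $R(X)=0$ by \eqref{neu}, while
\begin{align*}
\nabla X(p,p)&=\delta^{-1}w_\delta\,p_\rho\,(p\cdot N_\ell)+O(\ell^{\alpha-1}e),\\
\dv X-q&=\delta^{-1}w_\delta\,(N_\ell\cdot\nabla\rho-1)+O(\ell^{\alpha-1}),\\
hu\,\nabla q\cdot p&=-h\delta^{-2}w_\delta\,u\,p_\rho .
\end{align*}
By \eqref{angle} and Cauchy--Schwarz,
\begin{equation}\label{normal}
E(\delta)\lesssim\ell^{\alpha-1}+\Big(\ell^{2\alpha}+\frac{h^2}{\delta^2}\Big)M_\delta,\qquad h\leq\delta\leq\ell\leq\ell_0 .
\end{equation}

\smallskip
\emph{Proof of} (i). Let $L=h^{1/(1+2\alpha)}$ and $d=L^{1+\alpha}$, so that $h/d=L^\alpha$. We must show that $\delta^{-1}\int_{\rho<\delta}e\lesssim d^{-1}$, and may assume $h\leq\delta\leq d$. By \eqref{normal}, $E(d)\lesssim L^{\alpha-1}$. Hence, by \eqref{angle},
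\[
\int w_d\,|p\cdot N_L|^2\lesssim dE(d)+L^{2\alpha}\lesssim L^{2\alpha}.
\]
The field $(w_d-w_\delta)u^2N_L$ vanishes on $\p\Omega$, so its divergence has integral zero. We have $N_L\cdot\nabla\rho\geq1/2$ on a fixed collar, and $w_\delta/\delta\lesssim1$ outside it. Since $0\leq w_d-w_\delta\leq w_d$,
\[
\frac1\delta\int w_\delta u^2\lesssim\frac1d+L^{\alpha-1}+\frac1h\int w_d\,|u|\,|p\cdot N_L|\lesssim\frac1d+\frac{L^\alpha}h=\frac2d .
\]
Finally, \eqref{lag} with $q=w_\delta$ gives $\int w_\delta|p|^2\lesssim\int w_\delta u^2+h$. This proves (i).

\smallskip
\emph{Proof of} (ii). We first treat a single scale. Let $h\leq\ell\leq\ell_0$, and let $b$ be smooth with $|\nabla^jb|\leq\ell^{-j}$ for $j=0,1,2$. We claim that
\begin{equation}\label{onescale}
\Big|\int_{\p\Omega}b\,(N_\ell\cdot N)\,\cL\Big|\lesssim\ell^{\alpha-1}+\frac h\ell M .
\end{equation}
Choose $\delta=\max(\ell^{1+\alpha},\sqrt{h\ell})\in[h,\ell]$, and put $\vartheta=\ell^{2\alpha}+h/\ell$. Each of $\delta^2/\ell^2$, $h^2/\delta^2$ and $\delta\ell^{\alpha-1}$ is at most $\vartheta$. Take
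\[
X=b\,w_\delta N_\ell,\qquad q=w_\delta\,(N_\ell\cdot\nabla b-b/\delta).
\]
Differentiating, we find
\begin{align*}
|\nabla X(p,p)|&\lesssim\delta^{-1}w_\delta\Big[\Big(|p_\rho|+\frac\delta\ell|p|\Big)|p\cdot N_\ell|+\delta\ell^{\alpha-1}e\Big],\\
|\dv X-q|&\lesssim\delta^{-1}w_\delta\big[\,|1-N_\ell\cdot\nabla\rho|+\delta\ell^{\alpha-1}\big],\\
h|u\,\nabla q\cdot p|&\lesssim\delta^{-1}w_\delta\Big[\frac h\delta|u|\,|p_\rho|+\frac h\ell\,e\Big].
\end{align*}
By \eqref{angle}, the integrand in \eqref{rellich} is bounded by $C\delta^{-1}w_\delta\,[\,p_\rho^2+\vartheta(1+\rho/\delta)^2e\,]$. With \eqref{normal} this gives
\[
|R(X)|\lesssim1+E(\delta)+\vartheta M_\delta\lesssim\ell^{\alpha-1}+\frac{\ell^{2\alpha}}\delta+\frac h\ell M .
\]
Since $\delta\geq\ell^{1+\alpha}$, \eqref{onescale} follows from \eqref{neu}.

Now let $\|\cL\|_*<\infty$ be the norm of $\cL$ as a functional on $C^\alpha(\p\Omega)$. Given $\chi$ of norm $1$, extend it to $\tilde\Omega$ and let $\chi_\ell$ be its mollifications. Let $\ell$ run over the numbers $2^{-j}\ell_1\geq h$, $j\geq0$, where $\ell_1\leq\ell_0$ will be fixed. Put $c_{\ell_1}=\chi_{\ell_1}$ and $a_{\ell_1}=1$. For $\ell<\ell_1$ put $c_\ell=\chi_\ell-\chi_{2\ell}$ and $a_\ell=\ell^\alpha$. Then
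\[
\chi=\sum_\ell c_\ell+O(h^\alpha),\qquad|\nabla^jc_\ell|\lesssim a_\ell\,\ell^{-j}.
\]
On $\p\Omega$ we have $1=N_\ell\cdot N+\frac12|N_\ell-N|^2$, and $c_\ell|N_\ell-N|^2$ has $C^\alpha$ norm $O(a_\ell\ell^\alpha)$. So \eqref{onescale} and \eqref{trace} give, with a constant independent of $\ell_1$,
\[
\|\cL\|_*\lesssim\sum_\ell a_\ell\Big(\ell^{\alpha-1}+\frac h\ell M\Big)+h^\alpha M+\ell_1^\alpha\|\cL\|_* .
\]
Fix $\ell_1$ so that the last term can be absorbed. As $1/2<\alpha<1$, the sum is $O(1+h^\alpha M)$. This proves (ii).

\smallskip
\emph{Proof of} (iii). By \eqref{neu} and (ii), it suffices to bound $X\cdot\nu$ in $C^\alpha$, uniformly in $z$ and $\mu$, when $X=\kappa Y$ and $Y=X_z+X_{z^*}$. Up to a factor that is bounded in $C^\alpha$, $X\cdot\nu$ equals
\[
\chi(x')=Y'(x',f(x'))\cdot\nabla f(x')-Y_n(x',f(x')).
\]
We have $|\p^jY|\lesssim|x'|^{-j}$ and, by symmetry, $Y_n(x',0)=0$. Also $|f|\lesssim|x'|^{1+\alpha}$ and $|\nabla f|\lesssim|x'|^\alpha$. Hence $|\chi|\lesssim|x'|^\alpha$, and the function $Y_n(x',f(x'))$ has gradient $O(|x'|^{\alpha-1})$. If $|x'-x''|\leq|x'|/2$, then
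\[
|\chi(x')-\chi(x'')|\lesssim|x'-x''|^\alpha+|x'-x''|\,|x'|^{\alpha-1}\lesssim|x'-x''|^\alpha .
\]
For all other pairs the same bound follows from $|\chi|\lesssim|x'|^\alpha$.
\end{proof}

\subsection{The boundary layer on surfaces}

\begin{proposition}\label{surface}
For Neumann conditions, $n=2$ and $1/2<\alpha<1$, we have $M\lesssim(K/h)^{2/3}$.
\end{proposition}

For $\alpha=2/3$ this gives $K=1+h^{2/3}M\lesssim1+K^{2/3}$, so $K\lesssim1$. Theorem \ref{thm1}(b) then follows from Proposition \ref{layer}(iii) and Lemma \ref{morawetz}.

\begin{proof}
We show that $\|h\nabla e\|_{L^2}\lesssim K$ near the boundary. Take isothermal coordinates near a boundary point, in which $g=V(dx^2+dy^2)$ and $\Omega=\{y>f(x)\}$. We may assume that $f$ is defined on $\R$, with $f'\in C^\alpha$ and $|f'|\leq1/2$. Let $\eta$ be a smooth cutoff, equal to $1$ near the point, whose support has diameter much less than $r_1$. In this proof all operations are Euclidean, and we redefine
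\[
p=h\nabla u,\qquad e=Vu^2+|p|^2,\qquad\cL=Vu^2-|p|^2,\qquad F=(h^2\Delta+V)u .
\]
Each is $V$ times its previous value, and \eqref{lag} keeps its form. The change of chart alters $|p_\perp|$ by a bounded factor and an error $O(r|p|)$. So \eqref{mor} remains valid with $\Lambda=CK$. In particular
\begin{equation}\label{esup}
\|e\|_{L^\infty}+\|e\|_{L^2}^2\lesssim K/h .
\end{equation}

Let $\zeta=\eta\sqrt V$ and consider the localized stress tensor
\[
S=\zeta\,(2p\otimes p+\cL I),
\]
extended by zero to all of $\{y>f(x)\}$. It satisfies $\det S=\eta^2V\cL e$, and $S\nu=\zeta\cL\nu$ on the boundary. Since $\dv(2p\otimes p+\cL I)=u^2\nabla V+2F\nabla u$, the field $G=\dv S$ is continuous up to the boundary and $\|G\|_{L^1}\lesssim1$. For $j=1,2$ define
\[
m_j(x,y)=\int_y^\infty S_{1j}(x,t)\,dt,\qquad\Gamma_j(x,y)=\int_y^\infty G_j(x,t)\,dt .
\]
Then $m=(m_1,m_2)$ is $C^1$ up to the boundary, and
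\begin{equation}\label{dm}
\p_xm_j=S_{2j}+\Gamma_j,\qquad\p_ym_j=-S_{1j},\qquad\int\sup_y|\Gamma_j(x,y)|\,dx\lesssim1 .
\end{equation}

\smallskip
\emph{Step 1: $|m|\lesssim K$.} It suffices to consider $z\in\overline\Omega\cap\operatorname{supp}\eta$, since $m$ is constant on vertical segments outside this support. Let $\omega$ be a unit vector within angle $\pi/4$ of $(0,1)$, and put $\omega^\perp=(\omega_2,-\omega_1)$. The ray $z+r\omega$ stays above the graph. Integrating \eqref{dm} along it gives
\[
\omega^\perp\cdot m(z)=\int_0^\infty S(\omega^\perp,\omega^\perp)(z+r\omega)\,dr+O(1).
\]
Choose a smooth real function $\beta$, supported in this arc of directions, such that $\int\beta(\omega)\omega^\perp d\omega$ is the $j$th basis vector. Averaging against $\beta$, we get
\[
m_j(z)=\int\frac{\zeta\,\beta(\omega)}r\,\big(2|p_\perp|^2+\cL\big)+O(1).
\]
Split the integral with a smooth radial cutoff that varies on $h\leq r\leq2h$. The inner part is $O(K)$ by \eqref{esup}. In the outer part, the term with $p_\perp$ is $O(K)$ by \eqref{mor}. By \eqref{lag}, the term with $\cL$ is $O(1+h\int_{r>h}e\,r^{-2})$, which is $O(K)$ by the first bound in \eqref{mor}.

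\smallskip
\emph{Step 2: $\big|\int\eta^2V\cL e\big|\lesssim K^2$.} By \eqref{dm},
\[
\dv\big(m_2S_{11},\,m_2S_{21}\big)=\det S+S_{11}\Gamma_2+m_2G_1 .
\]
By Step 1, $\int m_2G_1=O(K)$. By Fubini and Step 1,
\[
\int S_{11}\Gamma_2=\int G_2(x,y)\big(m_1(x,f(x))-m_1(x,y)\big)=O(K).
\]
Put $\gamma(x)=m_2(x,f(x))$, a $C^1$ function supported in a fixed interval. On the boundary $\nu\,ds=(f',-1)\,dx$. So $S\nu=\zeta\cL\nu$ and \eqref{dm} give $\gamma'=\zeta\cL+\Gamma_2$. The divergence theorem now yields
\begin{equation}\label{det}
\int\det S=\int_\R f'\gamma\,\zeta\cL\,dx+O(K)=\frac12\int_\R f'\,(\gamma^2)'\,dx+O(K).
\end{equation}

For $\varphi\in C^1_0(\R)$ we have the equivalence
\[
\|\varphi\|_{L^1}+\sup_{\|\chi\|_{C^\alpha}\leq1}\Big|\int\chi\varphi'\Big|\ \approx\ \|\varphi\|_{L^1}+\iint\frac{|\varphi(x)-\varphi(x')|}{|x-x'|^{2-\alpha}}\,dx\,dx',
\]
since both sides are norms of the Besov space $B^{1-\alpha}_{1,1}$ \cite[2.3.8, 2.5.12, 2.11.2]{Tr}. For $\varphi=\gamma$ the left side is $O(K)$, by Proposition \ref{layer}(ii), \eqref{dm} and Step 1. As $|\gamma|\lesssim K$, the right side for $\varphi=\gamma^2$ is then $O(K^2)$. Since $f'\in C^\alpha$, the integral \eqref{det} is $O(K^2)$.

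\smallskip
\emph{Step 3: $\|\eta\,h\nabla e\|_{L^2}\lesssim K$.} Let $H=h^2\nabla^2u$, so that $\tr H=F-Vu$, and put $a=2(H-\tr H)p$. Then
\begin{equation}\label{ae}
h\nabla e-a=2Fp+hu^2\nabla V=O_{L^2}\big((hK)^{1/2}\big).
\end{equation}
The Cayley--Hamilton identity $H^2-(\tr H)H=-(\det H)I$ gives
\begin{equation}\label{CH}
|a|^2=2Vu\,p\cdot a-4|p|^2\det H-2F\,p\cdot a .
\end{equation}
We integrate each term against $\eta^2$. The last contributes $O((hK)^{1/2}\|\eta a\|_{L^2})$. For the first we use \eqref{ae}, \eqref{esup} and $p\cdot\nu=0$:
\[
\int2\eta^2Vu\,p\cdot a=-2h\int e\,\dv(\eta^2Vu\,p)+O(K)=2\int\eta^2V\cL e+O(K).
\]
This is $O(K^2)$ by Step 2.

The middle term of \eqref{CH} is exact. With $\Theta=|p|^2(p_1\,dp_2-p_2\,dp_1)$ we have
\[
4|p|^2\det H\,dx\wedge dy=h^2\,d\Theta,\qquad h|\Theta|=|p|^2\,|Hp^\perp|=\tfrac12|p|^2|a|,
\]
where $p^\perp=(p_2,-p_1)$; the last equality is seen by diagonalizing $H$. Thus $h^2\int d(\eta^2)\wedge\Theta=O((hK)^{1/2}\|\eta a\|_{L^2})$, and it remains to estimate the boundary term in Stokes' formula.

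We recall Young's integral \cite{Yo}. If $\varphi,\psi\in C^{\alpha'}$ on $I=[x_1,x_2]$ with $\alpha'>1/2$, then $\int_I\varphi\,d\psi$ exists, obeys the product rule, and differs from $\varphi(x_1)(\psi(x_2)-\psi(x_1))$ by at most $C|I|^{2\alpha'}[\varphi]_{C^{\alpha'}}[\psi]_{C^{\alpha'}}$. Apply Stokes' formula on $\{y>f(x)+\ep\}$. As $\ep\to0$, the traces of $p$ converge in $C^{\alpha'}$ for $1/2<\alpha'<\alpha$, so the boundary term converges to a Young integral. On $\p\Omega$ we have $p_2=f'p_1$, and the limit is therefore
\[
\pm h^2\int_\R\eta^2|p|^2p_1^2\,d(f').
\]
Divide the boundary into arcs of length comparable to $h$. By Young's estimate, \eqref{elliptic}, \eqref{mor} and \eqref{trace}, this term is at most a constant times
\[
h^{2+\alpha}\sum_zA_z^4\lesssim h^{2+\alpha}\cdot\frac Kh\cdot\frac Mh\leq K^2 .
\]
Altogether $\|\eta a\|_{L^2}^2\lesssim K^2+K\|\eta a\|_{L^2}$. With \eqref{ae}, this completes Step 3.

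\smallskip
Finally let $\delta=(h/K)^{2/3}$. For $0<t<\delta$,
\[
e(x,f(x)+t)\leq\int_0^\delta\big(\delta^{-1}e+|\p_ye|\big)(x,f(x)+s)\,ds .
\]
Integrate in $x$ over a patch where $\eta=1$. By Step 3 the result is $O(\delta^{-1}+\delta^{1/2}K/h)=O(\delta^{-1})$. Finitely many such patches cover $\p\Omega$. So the ratios defining $M$ are $O(\delta^{-1})$ for layers of width at most $c\delta$, and for wider layers this is trivial.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Let $\B$ be the unit ball of $\R^n$ and fix $x_0\in\p\B$. We first trap a quasimode near $x_0$, then deform the domain to obtain an eigenfunction, and finally repeat the construction on a sequence of scales.

\subsection{Trapped quasimodes}

\begin{lemma}\label{quasi}
Fix $1/3<\sigma<2/3$, $0<s<1$ and $N\geq1$. For every large $k$ there are
\begin{itemize}
\item a smooth diffeomorphism $\Xi$ of $\R^n$, equal to the identity outside a compact subset of $B(x_0,s)\setminus\{x_0\}$, with $\|\Xi-\id\|_{C^j}=O(k^{j-1-\sigma})$ for $j=0,1,2$;
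\item a number $\lambda=k+O(k^{1/3})$;
\item an $L^2$-normalized smooth function $v$ on $\Xi(\overline\B)$, supported in $B(x_0,s)$,
\end{itemize}
such that $|(\Delta+\lambda^2)v|\leq k^{-N}$ in $\Xi(\B)$ and $|\p_\nu v|\leq k^{-N}$ on its boundary.
\end{lemma}

\begin{proof}
Let $y=-\log|x|$, and let $\theta$ be the angle between $x$ and $x_0$. We restrict $\theta$ to a short closed interval $I\subset(0,s/2)$ with midpoint $\theta_0$. On functions of $(\theta,y)$,
\[
P:=|x|^2(\Delta+\lambda^2)=\p_y^2-(n-2)\p_y+\p_\theta^2+(n-2)\cot\theta\,\p_\theta+\lambda^2e^{-2y}.
\]
The new domain will be $\{y>f(\theta)\}$. Its Neumann condition reads $v_y-f'v_\theta=0$.

Put $\tau=\sigma-1/3>0$, $N'=N+3$, and $\psi=\exp(-k^{2/3-\sigma}(\theta-\theta_0)^2)$. Choose $a>0$ with $\mathrm{Ai}'(-2^{-2/3}a)=0$, and set $\lambda^2=k^2+ak^{4/3}$. A multiple $U_0$ of $\mathrm{Ai}(2^{1/3}(Y-a/2))$ satisfies
\[
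U_0''+(a-2Y)U_0=0,\qquad U_0(0)=1,\qquad U_0'(0)=0 .
\]
Let $\cS^m$ be the class of $k$-dependent smooth functions on $I$, or on $I\times[-1,\infty)$, all of whose Schwartz seminorms are $O(k^m)$.

\smallskip
\emph{The interior equation.} In the variables $Y=k^{2/3}y$ and $Z=ky$, and for odd $j\geq3$,
\begin{align*}
P\big(\psi e^{ik\theta}U(\theta,Y)\big)&=k^{4/3}\psi e^{ik\theta}\,(\p_Y^2+a-2Y+\mathcal R_1)U,\\
P\big(\psi e^{ijk\theta}W(\theta,Z)\big)&=k^2\psi e^{ijk\theta}\,(\p_Z^2+1-j^2+\mathcal R_j)W .
\end{align*}
Each $\mathcal R_j$ maps $\cS^m$ to $\cS^{m-\tau}$; the largest term is $2ik^{-1/3}\psi'/\psi$, in $\mathcal R_1$. We impose no boundary condition at this stage. So, by variation of constants, both leading operators have right inverses on the Schwartz space of $[-1,\infty)$. Truncated Neumann series then give functions
\begin{align*}
v_1&=\Re\big(\psi e^{ik\theta}U\big),&&U\in U_0+\cS^{-\tau},\\
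v_j[b]&=\Re\big(\psi e^{ijk\theta}W_j[b]\big),&&W_j[b]\in b(\theta)\,e^{-\sqrt{j^2-1}\,Z}+\cS^{m-\tau},
\end{align*}
which solve $Pv=O(k^{-N'})$ for $y\geq-1/k$. Here $b\in\cS^m$, $m\leq0$, is an arbitrary function of $\theta$, and $W_j[b]$ is linear in $b$.

\smallskip
\emph{The boundary condition.} We look for
\[
f=k^{-1}\Re\big(c(\theta)e^{2ik\theta}\big),\qquad v=v_1+\sum_{j\geq3\text{ odd}}v_j[b_j],\qquad c,\,b_j\in\cS^{-\sigma},
\]
with a finite sum. Let $\cT^m$ be the class of finite sums $\Re\sum_jd_j(\theta)e^{ijk\theta}$ over odd $j\geq1$, with $d_j\in\cS^m$. Multiplication by $kf$ or by $f'$ maps $\cT^m$ to $\cT^{m-\sigma}$.

Regard $(k\psi)^{-1}v_y$ and $(k\psi)^{-1}v_\theta-\Re(ie^{ik\theta})$ as functions of $\theta$ and $Z\in[-1,1]$. Together with all their $Z$-derivatives, they lie in $\cT^{-\sigma}$ and $\cT^{-\tau}$ respectively, uniformly in $Z$. For the first we use $U_0'(0)=0$ and $1/3+\tau=\sigma$. On the new boundary $Z=kf=O(k^{-\sigma})$. Taylor expansion in $Z$ to a fixed high order therefore gives
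\[
(k\psi)^{-1}(v_y-f'v_\theta)\big|_{y=f}=\cN+O(k^{-N'}),\qquad\cN\in\cT^{-\sigma}.
\]

Suppose that $\cN=\Re\sum d_je^{ijk\theta}\in\cT^{-m}$ for some $m\geq\sigma$. Add $\dot c,\dot b_j\in\cS^{-m}$ to $c,b_j$. We have
\[
\Re(2i\dot ce^{2ik\theta})\,\Re(ie^{ik\theta})=\Re\big(\dot ce^{ik\theta}-\dot ce^{3ik\theta}\big).
\]
So, by the bounds just stated, the change in $\cN$ is
\[
-\Re\Big(\dot ce^{ik\theta}-\dot ce^{3ik\theta}+\sum_{j\geq3}\sqrt{j^2-1}\;\dot b_je^{ijk\theta}\Big)\qquad\text{modulo }\cT^{-m-\tau}.
\]
Take $\dot c=d_1$, $\dot b_3=(d_1+d_3)/\sqrt8$, and $\dot b_j=d_j/\sqrt{j^2-1}$ for $j\geq5$. The new $\cN$ lies in $\cT^{-m-\tau}$. After finitely many steps, $\cN=O(k^{-N'})$.

\smallskip
Multiply $f$ by a fixed cutoff in $I$ that equals $1$ near $\theta_0$. Multiply $v$ by a fixed cutoff with small support that equals $1$ near $(\theta,y)=(\theta_0,0)$. Where these differ from $1$, $v$ and its derivatives are $O(k^{-\infty})$. The term $U_0$ gives $\|v\|_{L^2}^2\gtrsim k^{-1}$, so after normalization both errors are at most $k^{-N}$. Finally take $\Xi:y\mapsto y+\kappa(y)f(\theta)$, with the angular variables unchanged, where $\kappa$ is a fixed cutoff with small support and $\kappa(0)=1$.
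\end{proof}

\subsection{From quasimodes to eigenfunctions}
Fix a smooth nondecreasing function $\kappa$ with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$. For $0<r\leq1$ let
\[
X_r(x)=\kappa(|x-x_0|/r)\,(x-x_0).
\]
The matrix $\nabla X_r$ is symmetric, nonnegative and bounded uniformly in $r$. So for $t\geq0$ the map $\id+tX_r$ is a diffeomorphism of $\R^n$, and it fixes $B(x_0,r)$ pointwise.

\begin{lemma}\label{flow}
For each $0<\ep\leq1/2$ there is $C_\ep$ with the following property. Let $D$ be a smooth domain that is the image of $\B$ under a $2$-bi-Lipschitz map, and let $\lambda r\geq C_\ep$. Suppose that $v$ is smooth on $\overline D$, $L^2$-normalized and supported in $B(x_0,r)$, and that $|(\Delta+\lambda^2)v|$ and $|\p_\nu v|$ are at most $\lambda^{-n-2}$. Then for some $t\in[0,\ep]$ the domain $D^t=(\id+tX_r)D$ has a Neumann eigenvalue in $J=[\lambda^2-\lambda^{-n},\lambda^2+\lambda^{-n}]$, all of whose normalized eigenfunctions have mass less than $\ep$ outside $B(x_0,4r)$.
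\end{lemma}

\begin{proof}
The domains $D^t$ agree with $D$ in $B(x_0,r)$ and satisfy a uniform trace inequality. Hence
\[
\Big|\int_{D^t}(\nabla v\cdot\nabla\varphi-\lambda^2v\varphi)\Big|\lesssim\lambda^{-n-2}\|\varphi\|_{H^1(D^t)} .
\]
By the spectral theorem, $D^t$ has an eigenvalue in $J$ for every $t\in[0,\ep]$.

Pulled back to $D$, the Dirichlet form and the $L^2$ norm of $D^t$ are analytic in $t$. So the eigenvalues form analytic branches $E(t)$, and their derivatives are given by first-order perturbation theory \cite[Chapter VII]{Ka}. We have $|E'|\lesssim E$. By min-max comparison with $\B$, only $O(\lambda^n)$ branches ever meet $J$. Except at finitely many times, any two of these that meet are identical. At all other times, \emph{every} normalized real eigenfunction $u$ with eigenvalue $E=E(t)\in J$ satisfies
\[
-\frac{E'}E=\int_{D^t}\big(2\nabla Y(p,p)+\cL\dv Y\big),\qquad Y=X_r\circ(\id+tX_r)^{-1},
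\]
where $p$ and $\cL$ are formed with $h=E^{-1/2}$.

Here $\nabla Y\geq0$ everywhere, $2\nabla Y\geq I$ outside $B(x_0,3r)$, and $|\nabla\dv Y|\lesssim1/r$. Apply \eqref{lag}, with $F=0$, first to $q=\dv Y$ and then to a cutoff that rises from $0$ to $1$ between the radii $3r$ and $4r$. This gives
\[
-\frac{E'}E\geq\int_{D^t\setminus B(x_0,4r)}u^2-\frac C{\lambda r}.
\]
Suppose that the conclusion fails. Then, for $C_\ep$ large, $E'\leq-\ep\lambda^2/4$ at almost every time at which $E\in J$. Each branch thus spends time $O(\ep^{-1}\lambda^{-n-2})$ in $J$. These times cover $[0,\ep]$, so $\ep\lesssim\ep^{-1}\lambda^{-2}$. This is false for $\lambda\geq C_\ep$ large.
\end{proof}

\subsection{Construction of the domains}
We construct smooth diffeomorphisms $\Psi_1=\id,\Psi_2,\dots$ of $\R^n$ that fix $x_0$, with
\[
\|\Psi_{i+1}-\Psi_i\|_{C^1(2\B)}\leq\delta_i,\qquad\delta_{i+1}\leq\delta_i/2,
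\]
and $\delta_1$ small. The domain $\Psi_{i+1}(\B)$ will have an eigenvalue $E_i\geq i^2$, all of whose normalized eigenfunctions have mass less than $2^{-i}$ outside a ball $B(x_0,4r_i)$.

Once $\Psi_{i+1}$ is known, we choose $\delta_{i+1}$ as follows. If $\Psi\to\Psi_{i+1}$ in $C^1$, the coefficients of the pulled-back problems on $\B$ converge uniformly. So the resolvents and the spectral projections converge in norm. We may therefore take $\delta_{i+1}$ so small that, whenever $\|\Psi-\Psi_{i+1}\|_{C^1(2\B)}\leq2\delta_{i+1}$, the domain $\Psi(\B)$ has a normalized eigenfunction $\phi_i$ with eigenvalue within $1$ of $E_i$ and mass less than $2^{-i}$ outside $B(x_0,4r_i)$. This applies to $\Psi=\lim\Psi_i$ for every $i$, and we put $\Omega=\Psi(\B)$. It remains to describe the step from $\Psi_i$ to $\Psi_{i+1}$.

\smallskip
\emph{Part} (a). We keep each $\Psi_i$ equal to the identity near $x_0$. Choose $r_i\leq2^{-i}$ so that $\Psi_i=\id$ on $B(x_0,r_i)$. Choose $\ep\leq2^{-i}$ with $\ep\|X_{r_i}\circ\Psi_i\|_{C^{i+1}(2\B)}\leq\delta_i/2$. Let $\alpha_i=\frac23-\frac1{i+3}$, and apply Lemma \ref{quasi} with $\sigma\in(\alpha_i,2/3)$, $s=r_i$ and $N=n+3$. For large $k$ it gives $\Xi_i$ with
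\[
\|\Xi_i-\id\|_{C^{1,\alpha_i}}=O(k^{\alpha_i-\sigma})\leq\delta_i/2 .
\]
For large $k$, Lemma \ref{flow} also applies to $D=\Xi_i\Psi_i(\B)$, and it provides $t_i\leq\ep$ and $E_i$. Put
\[
\Psi_{i+1}=(\id+t_iX_{r_i})\circ\Xi_i\circ\Psi_i=\Psi_i+(\Xi_i-\id)+t_iX_{r_i}\circ\Psi_i .
\]
This map is again the identity near $x_0$. The series $\sum t_iX_{r_i}\circ\Psi_i$ converges in $C^\infty(2\B)$. The series $\sum(\Xi_i-\id)$ converges in $C^{1,\alpha}$ for every $\alpha<2/3$, and it is locally finite away from $x_0$. Since $r_i\to0$, (a) follows.

\smallskip
\emph{Part} (b). Fix $s$ much smaller than $\delta_i$. For large $k$ put $\varrho=k^{-i}$ and $r_i=s\varrho$. Let $\B_\varrho$ be the ball of radius $\varrho$ that is internally tangent to $\Psi_i(\B)$ at $x_0$. Near $x_0$, write the boundaries of $\Psi_i(\B)$ and $\B_\varrho$ as graphs $f$ and $f_\varrho$ over their common tangent plane, with unit normal $\mathbf e$. The shear
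\[
\Upsilon(x)=x+\big(1-\kappa(|x-x_0|/2r_i)\big)\,(f_\varrho-f)(x')\,\mathbf e
\]
is within $O(s)$ of the identity in $C^1$, with a dimensional constant once $k$ is large. It makes the domain coincide with $\B_\varrho$ in $B(x_0,r_i)$.

Transport Lemma \ref{quasi}, with $\sigma=1/2$, to $\B_\varrho$ by a similarity fixing $x_0$. We get a map $\Xi$ with $\|\Xi-\id\|_{C^1}=O(k^{-1/2})$, and a quasimode supported in $B(x_0,r_i)$ of frequency $\lambda\sim k^{i+1}$. Its errors are at most $\lambda^{-n-2}$ if $N$ is large in terms of $i$. Also $\lambda r_i\sim sk\to\infty$. So Lemma \ref{flow} applies to $D=\Xi\Upsilon\Psi_i(\B)$ with $\ep=s$, and we put
\[
\Psi_{i+1}=(\id+tX_{r_i})\circ\Xi\circ\Upsilon\circ\Psi_i .
\]
This is within $\delta_i$ of $\Psi_i$ in $C^1(2\B)$. The frequency $\lambda_i$ of $\phi_i$ satisfies $4r_i\leq\lambda_i^{-i/(i+1)}$. This proves (b), with $\mu_i=4r_i$. \qed

\section{Sup bounds and boundary traces}

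We close with the consequences at the wavelength scale. Let $\{\varphi_j\}$ be a real orthonormal basis of eigenfunctions, with frequencies $\lambda_j$. The first statement below extends the bounds of \cite{Gr,So1} to rough boundaries. The second extends, on surfaces, the trace bound that Tataru \cite{Ta} proved for smooth boundaries; it is sharp on the disc \cite{BHT}.

\begin{theorem}\label{thm3}
In each case of Theorem \ref{thm1}, for $\lambda\geq1$,
\[
\sup_{x\in\Omega}\sum_{\lambda_j\in[\lambda-1,\lambda]}\varphi_j(x)^2\leq C\lambda^{n-1}.
\]
In particular $\|\varphi_j\|_{L^\infty(\Omega)}\leq C(1+\lambda_j)^{\frac{n-1}2}$, and at most $C\lambda^{n-1}$ frequencies lie in $[\lambda-1,\lambda]$. In case (b), every cluster of frequency $\lambda$ also satisfies
\[
\|u\|_{L^2(\p\Omega)}\leq C\lambda^{1/3}\|u\|_{L^2(\Omega)}.
\]
\end{theorem}

\begin{proof}
The sum equals $\sup_{u\in\cU_h}u(x)^2$. This is $O(h^{1-n})$ by \eqref{elliptic} and \eqref{mor}, since $\Lambda=O(1)$ in all three cases. Integrating in $x$ counts the frequencies. In case (b), \eqref{trace} and Proposition \ref{surface} give $\int_{\p\Omega}u^2\lesssim M\lesssim h^{-2/3}$ for $u\in\cU_h$.
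\end{proof}

\begin{remark}
The Neumann eigenfunctions of Theorem \ref{thm2}(b) have sup norm at least $\lambda^{\frac n2-o(1)}$. Thus on $C^1$ domains the elementary Neumann bound $O(\lambda^{n/2})$ cannot be improved by any power of $\lambda$, although the Dirichlet eigenfunctions of the same domains are $O(\lambda^{\frac{n-1}2})$.
\end{remark}

\end{document}
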